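\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3.25cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\N{\mathbb{N}}
\def\K{\mathbb{K}}
\def\Qb{\overline{\mathbb{Q}}}
\def\hh{\hat{h}}
\def\dd{\mathfrak{d}}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\cF{\mathcal{F}}
\def\cV{\mathcal{V}}
\def\cA{\mathcal{A}}
\def\End{\operatorname{End}^N_d}
\def\PGL{\operatorname{PGL}}
\def\Div{\operatorname{div}}
\def\Voj{\mathrm{Voj}}

\begin{document}

\title[Rescalings and uniform boundedness]{Rescalings, Vojta's inequality and uniform boundedness of preperiodic points}
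\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences of endomorphisms of projective space over number fields of bounded degree.
It is shown that Vojta's conjectural height inequality, with empty divisor, implies the uniform boundedness conjecture of Morton and Silverman in every dimension and degree. It also implies the dynamical Lang conjecture.
Implications of this kind were previously known for polynomials in one variable.
The proofs treat a degenerating sequence as a single dynamical system and look for a moving frame in which its height drops.
\end{abstract}

\maketitle

\section{Introduction}

The endomorphisms of $\P^N$ of degree $d\ge 2$ form an affine open subset $\End$ of a projective space.
By Northcott's theorem, a map $f\in\End(K)$ over a number field $K$ has finitely many preperiodic points in $\P^N(K)$.
Morton and Silverman~\cite{MS} conjectured that their number is bounded in terms of $N$, $d$ and $[K:\Q]$ alone.
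A counterexample would be a sequence of maps whose heights tend to infinity, so this is a question about degeneration.
Our purpose is to prove that the conjecture follows from Vojta's height inequality, for all $N$ and $d$.
We stress that Vojta's inequality is itself a conjecture. What we establish is the implication.

Unconditional results over number fields concern special maps or depend on more data.
Merel's theorem~\cite{Merel} covers Latt\`es maps of $\P^1$, and a recent preprint of R.~Zhang~\cite{Zhang} treats unicritical polynomials of degree at least $4$.
On $\P^1$, bounds in terms of the number of places of bad reduction are due to Benedetto~\cite{Benedetto} and Yap~\cite{Yap}.
For function fields see Ji and Xie~\cite{JiXie}.
The work closest to ours is that of Looper~\cite{Looper1,Looper2}. She proved the conjecture for polynomials in one variable over a fixed number field, assuming the $abcd$ conjecture, which follows from Vojta's conjecture with truncated counting functions.
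For abelian varieties, Abramovich and V\'arilly-Alvarado~\cite{AVA} deduced from Vojta's conjecture a bound on full level structures, and Gao and Gu~\cite{GaoGu} deduced uniform boundedness of torsion from a conjecture of Szpiro type.
To our knowledge, no standard Diophantine conjecture was known to imply uniform boundedness for all quadratic rational maps, or for all endomorphisms of $\P^2$ of a given degree.

Our strategy has parallels with Kiwi's work on rescaling limits~\cite{Kiwi}.
He regards a degenerate holomorphic family of rational maps as one map over a field of Puiseux series, and looks for moving frames in which the family has a non-trivial limit.
To handle sequences, he builds frames out of periodic points and resolves the iterates on a variety of maps with marked points.
Our steps are analogous, with heights in place of a single absolute value.
A sequence of maps becomes one map over a large field.
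We resolve its iterates on a variety of maps with $q$ marked points, where the degeneration is recorded by a divisor whose multiplicities are non-Archimedean escape rates.
Vojta's inequality on this variety then shows that a frame built from rational preperiodic points lowers the height of the sequence by an unbounded factor. This is absurd if the original coordinates were well chosen.

Several ideas are borrowed.
Ultrafilters were brought to the degeneration of rational maps by Luo~\cite{Luo} and by Favre and Gong~\cite{FG}, and descent from points of small height appears in the work of Chatzidakis and Hrushovski~\cite{CH}.
Uniformity is obtained from fibered powers by Caporaso, Harris and Mazur~\cite{CHM}, and by Ih~\cite{Ih} under Vojta's conjecture.
Lemma~\ref{lem:sections} is a form of Viehweg's fibered product argument~\cite{Viehweg}, with vanishing theorems used as in Koll\'ar~\cite{Kollar}.
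Cross-ratios of small points are central in~\cite{Looper1,Looper2}.

\subsection*{Vojta's inequality}
Heights are absolute and logarithmic. For a number field $K\subset\Qb$ let
$$\dd(K)=\frac{\log|\operatorname{disc}K|}{[K:\Q]}.$$

\begin{definition}
\label{def:vojta}
Let $k$ be a number field and $D\ge1$. We say that $\Voj(k,D)$ {\sf holds} if, for every smooth integral projective scheme $X$ over $k$, every ample divisor $A$ on $X$ and every $\varepsilon>0$, there exist a proper closed subset $Z\subset X$ and a constant $c$ such that
$$h_{K_X}(P)\le \dd(k(P))+\varepsilon\, h_A(P)+c$$
for all $P\in X(\Qb)\setminus Z$ with $[k(P):k]\le D$. Here $K_X$ is a canonical divisor.
\end{definition}

Vojta's conjecture~\cite[Conjecture~2.1]{Vojta98}, in the case of the empty divisor, asserts that $\Voj(k,D)$ always holds.
For $D=1$ the discriminant term is constant, and we have a special case of his main conjecture on rational points~\cite[Conjecture~3.4.3]{Vojta87}.
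No truncated counting function is involved.

\subsection*{Preperiodic points}

\begin{introtheorem}
\label{ithr:1}
Assume that $\Voj(k,D)$ holds. For all $N\ge1$ and $d\ge2$ there is a constant $B$ with the following property. If $K$ is an extension of $k$ of degree at most $D$ and $f\in\End(K)$, then $f$ has at most $B$ preperiodic points in $\P^N(K)$.
\end{introtheorem}

Thus Vojta's conjecture for $k$-rational points implies uniform boundedness over $k$.
If $\Voj(\Q,D)$ holds for all $D$, we obtain the full conjecture of Morton and Silverman.
By a result of Fakhruddin~\cite{Fakhruddin}, the torsion subgroup of an abelian variety over a number field then has order bounded in terms of the dimension and the degree of the field.

\subsection*{Small points}
For $f\in\End(K)$ let $\hh_f$ be the canonical height~\cite{CS}, let $h(f)$ be the height of the point formed by the coefficients of $f$, and put
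$$H_K(f)=1+\min\{h(M^{-1}\circ f\circ M)\mid M\in\PGL_{N+1}(K)\}.$$

\begin{introtheorem}
\label{ithr:2}
Assume that $\Voj(k,D)$ holds. For all $N\ge1$ and $d\ge2$ there exist $\delta>0$ and $b\ge1$ such that, if $K$ is an extension of $k$ of degree at most $D$ and $f\in\End(K)$, then:
\begin{enumerate}
\item The points $x\in\P^N(K)$ with $\hh_f(x)\le\delta H_K(f)$ lie on a hypersurface of degree at most $b$.
\item If $x\in\P^N(K)$ has a Zariski dense orbit, then $\hh_f(x)\ge\delta H_K(f)$.
\end{enumerate}
\end{introtheorem}

For $N=1$, the height of $f$ in moduli space and the logarithm of the norm of its minimal resultant are both $O(H_K(f))$. Hence (2) contains the dynamical Lang conjecture~\cite[Conjecture~4.98]{Silverman}.
The constants in both theorems are not effective.

\subsection*{Outline}
Section~\ref{sec:examples} contains examples, which are not used later.
In Section~\ref{sec:single} we turn a sequence of maps into one dynamical system and define its scale and its rescalings.
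In Section~\ref{sec:powers} we resolve the iterates on fibered powers and prove a height inequality. Vojta's inequality enters only there, in Corollary~\ref{cor:vojta}.
In Section~\ref{sec:rescalings} we construct a rescaling out of small points.
Theorems~\ref{ithr:1} and~\ref{ithr:2} are deduced in Section~\ref{sec:uniform}.

\section{Examples}
\label{sec:examples}

\subsection{Twists}
The map $f_c(z)=z+c/z$ has height $h(c)$. In the frame $M(z)=\sqrt{c}\,z$ it becomes $z+1/z$. So the growth of $h(f_c)$ is only due to the coordinate, although a better coordinate may require an extension of the field. The scale defined in Section~\ref{sec:single} discards growth of this kind.

\subsection{Quadratic polynomials}
The degenerate family $z^2-t^{-2}$ is one map over $\C((t))$, with lift
$$G(x_0,x_1)=(t^2x_0^2,\ t^2x_1^2-x_0^2).$$
At $(1,0)$ the $q$-th iterate of $G$ vanishes to order $2^q-2$ in $t$.
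If $\beta$ is a finite fixed point, then $G(t,t\beta)=t^3(t,t\beta)$, and the order at $(t,t\beta)$ is $3(2^q-1)$.
Orders of this kind are the multiplicities of the divisors $\Theta_i$ in Lemma~\ref{lem:theta}. They depend on the marked point, which is why the iterates have to be resolved.

\subsection{Elliptic curves}
Let $q\ge6$ be even and let $X$ be a smooth projective model of the $q$-fold fibered power of the Legendre family $y^2=x(x-1)(x-\lambda)$. The forms
$$\lambda^j\,d\lambda\wedge\frac{dx_1}{y_1}\wedge\dots\wedge\frac{dx_q}{y_q},\qquad 0\le j\le \frac q2-2,$$
are regular on $X$; they correspond to cusp forms of weight $q+2$.
Hence $h_{K_X}\ge(q/2-2)h(\lambda)-O(1)$ off a proper closed subset.
A tuple of torsion points has height $O(h(\lambda)+1)$, so Vojta's inequality bounds $h(\lambda)$ for all such rational tuples off a proper closed subset.
Proposition~\ref{pro:height} replaces these forms for an arbitrary polarized map.

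\subsection{Invariant subvarieties}
The map $f_c(x,y)=(x^2,y^2+cy)$ extends to $\P^2$ and has a fixed point with eigenvalue $c$. So $H_K(f_c)\to\infty$ as $h(c)\to\infty$, while $\hh_{f_c}(x,0)=h(x)$.
Therefore the hypersurface in Theorem~\ref{ithr:2} cannot be replaced by a set of bounded size.
To prove Theorem~\ref{ithr:1} we must consider invariant subvarieties, each with its own scale.

\section{From sequences to a single dynamical system}
\label{sec:single}

\subsection{The field $\Omega$}
Fix a non-principal ultrafilter on $\N$. A property holds for {\sf almost all $n$} if it holds on a set of the ultrafilter.
For sequences of real numbers, $\alpha\le\beta$ means that $\alpha_n\le\beta_n$ for almost all $n$.
A {\sf constant} is a real number independent of $n$.
We write $\alpha=O(\beta)$ if $|\alpha|\le C\beta$ for some constant $C$, and $\alpha=o(\beta)$ if this holds for every constant $C>0$.
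For a sequence $H\ge1$, either $H=O(1)$ or $1=o(H)$. We call $H$ {\sf bounded} or {\sf unbounded} accordingly.

Let $\Omega$ be the ring of sequences of algebraic numbers of bounded degree, where two sequences are identified if they agree for almost all $n$.
It is an algebraically closed field which contains $\Qb$ as the constant sequences.
A point, variety or morphism over $\Omega$ involves finitely many coefficients, so it is represented by a sequence of objects over $\Qb$, which we indicate by a subscript $n$.
A constructible condition on the coefficients holds over $\Omega$ if and only if it holds for almost all $n$.

The height of a point $x$ of projective space over $\Omega$ is the sequence $h(x)=(h(x_n))$. The height of a non-zero vector is that of the point it spans. For $H\ge1$ let
$$\Omega_H=\{a\in\Omega\mid h(a)=O(H)\},\qquad \Omega_H^\circ=\{a\in\Omega\mid h(a)=o(H)\}.$$

\begin{lemma}
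\label{lem:fields}
The set $\Omega_H$ is an algebraically closed field containing $\Qb$, and it equals $\Qb$ if $H$ is bounded.
If $H$ is unbounded, $\Omega_H^\circ$ is also an algebraically closed field containing $\Qb$.
A point of projective space is defined over $\Omega_H$, respectively $\Omega_H^\circ$, if and only if its height is $O(H)$, respectively $o(H)$.
\end{lemma}

\begin{proof}
The height of a sum, a product, an inverse or a root of a monic polynomial is at most the sum of the heights of the numbers involved, plus a constant~\cite[Chapter~1]{BG}.
The height of a point is at least that of each affine coordinate and at most the sum of these heights.
Finally, a sequence of bounded height and degree takes finitely many values by Northcott's theorem, so it is constant for almost all $n$.
\end{proof}

From now on we fix $k$, $D$ and a sequence of fields $k\subset K_n\subset\Qb$ with $[K_n:k]\le D$.
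Let $\K\subset\Omega$ be the subfield of sequences with $a_n\in K_n$.

\subsection{Systems and moving frames}

\begin{definition}
A {\sf system} $(V,g)$ consists of a normal irreducible subvariety $V\subset\P^N_\Omega$ of positive dimension, embedded by a complete linear series, and a morphism $g:V\to V$ given by forms of degree $d\ge2$ without common zeros on $V$.
It is {\sf defined over} a subfield of $\Omega$ if the graph of $g$ is.

A {\sf moving frame} is an element $M\in\PGL_{N+1}(\Omega)$. The system {\sf in the frame $M$} is $(M^{-1}V,M^{-1}\circ g\circ M)$.
\end{definition}

For almost all $n$, the map $g_n:V_n\to V_n$ is given by forms without common zeros, and has a canonical height $\hh_n=\lim_j d^{-j}h\circ g_n^j$.
Put $\hh(x)=(\hh_n(x_n))$ for $x\in V(\Omega)$.
This does not depend on the frame, and $\hh(g(x))=d\,\hh(x)$.

\begin{lemma}
\label{lem:canonical}
If $(V,g)$ is defined over $F\subset\Omega$, then $g$ is given by forms with coefficients in $F$.
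If moreover $F\subset\Omega_H$, there is a constant $C$ such that $|\hh(x)-h(x)|\le CH$ for all $x\in V(\Omega)$.
\end{lemma}

\begin{proof}
Let $g$ be given by $G=(G_0,\dots,G_N)$.
The tuples $G'$ of forms of degree $d$ such that $G'_i(x)y_j=G'_j(x)y_i$ on the graph form a vector space defined over $F$.
For such a tuple the ratios $G_i'/G_i$ glue to a regular function on $V$, which is constant.
Some tuple over $F$ is non-zero on $V$, so we may take $G$ over $F$.

By the Nullstellensatz there are identities $x_i^e=\sum_jU_{ij}G_j$ on $V$, with forms $U_{ij}$ over $F$.
They hold on $V_n$ for almost all $n$, and all coefficients have height $O(H)$.
The usual estimate at each place gives a constant $C$ such that, for almost all $n$, we have $|h(g_n(y))-d\,h(y)|\le CH_n$ on $V_n(\Qb)$. A telescoping sum finishes the proof.
\end{proof}

\subsection{The scale of a system}
The group $\PGL_{N+1}(\Omega)$ acts on the Chow point of the graph of $g$. Let $O$ be the orbit and $\overline O$ its Zariski closure.
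Let $F_{\mathrm{mod}}$ be the algebraic closure in $\Omega$ of the smallest field of definition of $\overline O$, and choose a transcendence basis $\tau_1,\dots,\tau_l$ of $F_{\mathrm{mod}}$ over $\Qb$.

\begin{definition}
The {\sf scale} of $(V,g)$ is
$$H=1+h(\tau_1)+\dots+h(\tau_l).$$
If $H$ is unbounded, a moving frame is a {\sf rescaling} if in this frame the system is defined over $\Omega_H^\circ$.
\end{definition}

The field $F_{\mathrm{mod}}$ does not depend on the frame, and we use the same basis in all frames.

\begin{lemma}
\label{lem:scale}
Let $H$ be the scale of $(V,g)$. In some moving frame the system is defined over $\Omega_H$. If $H$ is unbounded, there is no rescaling.
\end{lemma}

\begin{proof}
The points over $F_{\mathrm{mod}}$ are dense in $\overline O$, and $O$ is open in $\overline O$. So in some frame the system is defined over $F_{\mathrm{mod}}$, which lies in $\Omega_H$ by Lemma~\ref{lem:fields}.
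If there were a rescaling, $O$ would be the orbit of a point over $\Omega_H^\circ$, and $\overline O$ would be defined over this field.
Then $F_{\mathrm{mod}}\subset\Omega_H^\circ$ and $H=1+o(H)$, which is impossible for unbounded $H$.
\end{proof}

The first frame in the lemma need not be defined over $\K$. As in~\cite[Section~5]{Kiwi}, we can replace it by a frame attached to marked points.

\begin{lemma}
\label{lem:frame}
Let $(V,g)$ be defined over $\K$, with scale $H$. Let $z_0,\dots,z_{N+1}\in V(\K)$ be in general position and put $H'=H+\sum\hh(z_i)$.
Let $M\in\PGL_{N+1}(\K)$ send the standard projective frame to these points. In the frame $M$ the system is defined over $\K\cap\Omega_{H'}$.
\end{lemma}

\begin{proof}
Take a frame $M_0$ in which the system is defined over $\Omega_H$.
By Lemma~\ref{lem:canonical} the points $M_0^{-1}z_i$ have height $O(H')$. Hence $M_0^{-1}M$ is defined over $\Omega_{H'}$, and so is the system in the frame $M$.
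It is also defined over $\K$, and its smallest field of definition lies in both fields.
\end{proof}

\subsection{Small points and generic points}
Let $(V,g)$ be defined over $\K$, with scale $H$. A point $x\in V(\K)$ is {\sf small} if $\hh(x)=o(H)$. The image of a small point under $g$ is small.

Let $F\subset\Omega$ be a field of definition of the system. A point of $V(\Omega)$ is {\sf generic over $F$} if it lies in no proper closed subset defined over $F$.
Points $x_1,\dots,x_q$ are {\sf independent over $F$} if each $x_i$ is generic over $F(x_1,\dots,x_{i-1})$. Equivalently, the tuple is generic in $V^q$, so this property passes to subtuples in any order.

\begin{lemma}
\label{lem:generic}
If the small points are Zariski dense and $F$ is countable, then the small points which are generic over $F$ are Zariski dense.
\end{lemma}

\begin{proof}
Let $Z_1$ be any proper closed subset of $V$, and let $Z_2,Z_3,\dots$ list those defined over $F$.
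For each $j$ choose a small point $x^{(j)}$ outside $Z_1\cup\dots\cup Z_j$.
Let $I_j$ be the set of $n\ge j$ such that $x^{(j)}_n\in V_n(K_n)$ avoids $Z_{1,n},\dots,Z_{j,n}$ and $\hh_n(x_n^{(j)})\le H_n/j$. It belongs to the ultrafilter.
For $n\in I_1$ put $x_n=x_n^{(j)}$, where $j$ is the largest index with $n\in I_j$.
For every $i$ and all $n\in I_1\cap I_i$, we have $x_n\notin Z_{i,n}$ and $\hh_n(x_n)\le H_n/i$.
So $x$ is small and avoids every $Z_i$.
\end{proof}

\section{Degenerations and fibered powers}
\label{sec:powers}

In this section $(V,g)$ is a system with unbounded scale $H$, defined over $\K\cap\Omega_H$.
Choose a field of definition $F_0\subset\K\cap\Omega_H$ which is finitely generated over $k$, and a point $s\in\P^\nu(F_0)$ with $F_0=k(s)$. We regard $V$ as a variety over $F_0$.
By Lemma~\ref{lem:canonical} there is a constant $C_0$ such that
\begin{equation}
\label{eq:bounds}
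h(s)\le C_0H\qquad\text{and}\qquad h(g^j(x))\le C_0H
\end{equation}
for all small $x$ and all $j\ge0$.

We will introduce an integer $q$, and it is essential that the constants called $C$ below do not depend on $q$. Terms written $O(1)$ may depend on $q$. They are harmless because $H$ is unbounded.

\subsection{Resolving the iterates}
Let $S\subset\P^\nu_k$ be the closure of $s$, and let $\cV\subset S\times\P^N$ be the closure of $V$.
After clearing denominators, $g$ is given by a tuple $G$ of forms over $k$ of some bidegree $(a,d)$ on $\P^\nu\times\P^N$.
The common zeros of $G$ on $\cV$ do not meet the generic fiber.
Hence there is a form $\rho$ on $\P^\nu_k$, not identically zero on $S$, such that $G$ has no common zero on the part of $\cV$ over $\{\rho\ne0\}$. By continuity, $G$ maps this part to itself.
The iterate $g^q$ is given by the $q$-th iterate $G^{(q)}$ of $G$, of some bidegree $(a_q,d^q)$.

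Given $q\ge1$, consider the function field of $V^q$ as an extension of $k$. By resolution of singularities it has a smooth projective model $X=X_q$ over $k$ such that:
\begin{itemize}
\item the projection $\pi:X\to S$, the marked points $\xi_i:X\to\P^N$ and their iterates $\eta_i=g^q\circ\xi_i$ are morphisms, for $i=1,\dots,q$;
\item the divisor $\Div(\rho\circ\pi)$ has simple normal crossing support.
\end{itemize}
This is the counterpart of the resolution in~\cite[Section~6]{Kiwi}.
Let $B$, $A_i$ and $A_i'$ be the pullbacks of the hyperplane class by $\pi$, $\xi_i$ and $\eta_i$.

\begin{lemma}
\label{lem:theta}
There are effective divisors $\Theta_i$, with support in that of $\Div(\rho\circ\pi)$, such that
$$A_i'\sim a_qB+d^qA_i-\Theta_i.$$
\end{lemma}

\begin{proof}
The components of $G^{(q)}(\pi,\xi_i)$ are sections of $a_qB+d^qA_i$ which define the morphism $\eta_i$. The relation holds with $\Theta_i$ their fixed divisor.

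To find the multiplicity of a prime divisor $Y\subset X_\C$ in $\Theta_i$, take a holomorphic arc crossing $Y$ transversally at a general point, at $t=0$.
Lift $\pi$ and $\xi_i$ along the arc to vectors $s(t)$ and $x(t)$ which do not vanish at $t=0$.
The holomorphic family $G(s(t),\cdot)$ is a single map over $\C((t))$. With $|t|=e^{-1}$, the multiplicity is
$$-\log\|G^{(q)}(s(t),x(t))\|.$$
If $Y$ is not contained in $\{\rho\circ\pi=0\}$, the family is not degenerate. Then $G^{(q)}(s(0),x(0))\ne0$ and the multiplicity is zero.
\end{proof}

\subsection{Adjoint linear series}
Let $\mu:\widetilde V\to V$ be a resolution over $F_0$ and put $\cK=\mu_*\omega_{\widetilde V}$.
This sheaf is torsion free of rank one, and does not depend on the resolution. Let
$$E_m=H^0(V,\cK(m)),$$
and fix $m\ge1$ with $r=\dim E_m\ge2$.
The generic fiber of $\pi$ is a resolution of $V^q$, as is $\widetilde V^q$. By the K\"unneth formula, the space of sections of $K_X+m\sum A_i$ on the generic fiber is $E_m^{\otimes q}$.

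\begin{lemma}
\label{lem:sections}
There is an integral divisor $L$ on $X$ with the following properties.
\begin{enumerate}
\item We have
$$L\sim_\Q\frac m{d^q}\sum_{i=1}^qA_i'+\beta B+\Delta,$$
where $1\le\beta\le2$ and $0\le\Delta\le\Div(\rho\circ\pi)$.
\item On the generic fiber of $\pi$ the divisor $L$ is equivalent to $m\sum A_i$, and the global sections of $K_X+L+\nu B$ span $E_m^{\otimes q}$ over $F_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Theta=md^{-q}\sum\Theta_i$ and $\Delta=\Theta-\lfloor\Theta\rfloor$.
Choose a rational number $\beta\in[1,2]$ such that $b=\beta+mqa_qd^{-q}$ is an integer, and let
$$L=bB+m\sum A_i-\lfloor\Theta\rfloor.$$
Lemma~\ref{lem:theta} gives (1) and the first assertion of (2).

The map $(\pi,\eta_1,\dots,\eta_q)$ is generically finite onto its image, since $g$ is finite. So for $j\ge0$ the divisor $L+jB-\Delta$ is nef and big.
The divisor $\Delta$ has simple normal crossing support and coefficients in $[0,1)$.
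By the Kawamata--Viehweg theorem~\cite[Theorem~9.1.18]{Laz},
$$H^i(X,\cO_X(K_X+L+jB))=0\qquad\text{for } i>0,\ j\ge0.$$
Taking $j$ large, the Leray spectral sequence and Serre's theorems show that $R^i\pi_*\cO_X(K_X+L)=0$ for $i>0$.
Hence the sheaf $\cF=\pi_*\cO_X(K_X+L)$ on $\P^\nu$ satisfies $H^i(\P^\nu,\cF(j))=0$ for all $i>0$ and $j\ge0$.
Thus $\cF$ is $\nu$-regular, and $\cF(\nu)$ is globally generated by Mumford's theorem~\cite[Theorem~1.8.3]{Laz}.
Its stalk at the generic point of $S$ is $E_m^{\otimes q}$.
\end{proof}

Note that the losses $\beta B$, $\Delta$ and $\nu B$ are paid once, and not once for each marked point.

\subsection{Heights of tuples}
Let $W$ be the dual of $E_m\otimes_{F_0}\Omega$.
Evaluation at a point $x\in V(\Omega)$ which is generic over $F_0$ gives a non-zero vector $\psi(x)\in W$, defined up to a scalar.

Points $x_1,\dots,x_q\in V(\K)$ which are independent over $F_0$ determine an embedding $k(X)\to\K$, and hence a point $P\in X(\K)$.
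For any proper closed subset of $X$, the point $P_n$ avoids it for almost all $n$.

\begin{proposition}
\label{pro:height}
There is a constant $C$ such that for every $q$ there is an injective linear map $T:W^{\otimes q}\to\Omega^\ell$, for some $\ell$, with
$$h\bigl(T(\psi(x_1)\otimes\dots\otimes\psi(x_q))\bigr)\le h_{K_X}(P)+CH$$
for all small points $x_1,\dots,x_q$ independent over $F_0$.
\end{proposition}

\begin{proof}
Let $\sigma_1,\dots,\sigma_\ell$ be a basis of the global sections of $K_X+L+\nu B$, and let $T$ be the pairing with their images in $E_m^{\otimes q}$. It is injective by Lemma~\ref{lem:sections}(2).
The vector in the statement spans the point $[\sigma_1(P):\dots:\sigma_\ell(P)]$. Its height is therefore at most
$$h_{K_X}(P)+h_L(P)+\nu\,h(s)+O(1).$$
Since $P$ is outside the support of the effective divisor $\Div(\rho\circ\pi)-\Delta$, we have $h_\Delta(P)\le(\deg\rho)\,h(s)+O(1)$.
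By Lemma~\ref{lem:sections}(1),
$$h_L(P)\le\frac m{d^q}\sum_{i=1}^qh(g^q(x_i))+(2+\deg\rho)\,h(s)+O(1).$$
Using \eqref{eq:bounds} and $q\le d^q$, we may take $C=(m+2+\deg\rho+\nu)C_0+1$.
\end{proof}

\begin{corollary}
\label{cor:vojta}
Assume that $\Voj(k,D)$ holds. There is a constant $C$ such that, for every $q$ and all small points $x_1,\dots,x_q$ independent over $F_0$,
$$h\bigl(T(\psi(x_1)\otimes\dots\otimes\psi(x_q))\bigr)\le CH.$$
\end{corollary}

\begin{proof}
We have to bound $h_{K_X}(P)$. Let $A$ be ample on $X$.
The point $P$ is defined over $k(s,x_1,\dots,x_q)\subset\Omega_H$, so $h_A(P)=O(H)$. Choose $\varepsilon>0$ with $\varepsilon h_A(P)\le H$.
For almost all $n$, the point $P_n\in X(K_n)$ avoids the exceptional set of Definition~\ref{def:vojta}. Hence
$$h_{K_X}(P)\le\bigl(\dd(k(P_n))\bigr)_n+H+O(1).$$

For almost all $n$, the field $k(P_n)$ lies in the field $K_n'\subset K_n$ generated over $k$ by the affine coordinates of $s_n,x_{1,n},\dots,x_{q,n}$.
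Since $[K_n':k]\le D$, at most $D$ of these coordinates suffice to generate $K'_n$.
By \eqref{eq:bounds} each has height at most $C_0H_n$, and each has degree at most $D'=D[k:\Q]$ over $\Q$.
The function $\dd$ is increasing in field extensions and subadditive in composita.
Moreover $\dd(\Q(\alpha))\le2D'h(\alpha)+\log D'$ if $\alpha$ has degree at most $D'$, by Mahler's bound for the discriminant~\cite[Section~1.6]{BG}. Therefore
$$\dd(k(P_n))\le\dd(k)+D(2D'C_0H_n+\log D').$$
This bound does not depend on $q$, and the corollary follows from Proposition~\ref{pro:height}.
\end{proof}

\section{From small points to rescalings}
\label{sec:rescalings}

The following statement is the core of both theorems.

\begin{theorem}
\label{thr:main}
Assume that $\Voj(k,D)$ holds. For every system defined over $\K$, the small points are not Zariski dense.
\end{theorem}

Until its proof, we keep the notation of Section~\ref{sec:powers}, and we assume that $\Voj(k,D)$ holds and that the small points are dense. Our goal is to construct a rescaling.

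\subsection{Cross-ratios}
Fix a basis of $W$ and a vector $\psi(x)$ for each generic point $x$.
Write $[y_1,\dots,y_r]$ for the determinant of $\psi(y_1),\dots,\psi(y_r)$.
It is non-zero when the points are independent over $F_0$, since the elements of a basis of $E_m$ satisfy no linear relation on $V$.

A {\sf configuration} is a tuple $u=(y_1,y_2,y_3,y_4,w)$ of $r+2$ small points independent over $F_0$, where $w$ stands for the last $r-2$ points. Put
$$p(u)=[y_1,y_3,w]\,[y_2,y_4,w],\qquad p'(u)=[y_1,y_4,w]\,[y_2,y_3,w].$$
The {\sf cross-ratio} $\chi(u)=p(u)/p'(u)$ depends neither on the basis nor on the vectors chosen.

\begin{lemma}
\label{lem:cross}
There is a constant $C_1$ such that
$$\sum_{i=1}^qh(\chi(u_i))\le C_1H$$
for every $q$ and all configurations $u_1,\dots,u_q$ whose $q(r+2)$ points are independent over $F_0$.
\end{lemma}

\begin{proof}
Let $R_i$ be the list of $2r$ points $y_1,y_2,y_3,y_4,w,w$ taken from $u_i$. For each of the $(2r)^q$ elements $x=(x_1,\dots,x_q)$ of $R_1\times\dots\times R_q$ let
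$$v_x=T(\psi(x_1)\otimes\dots\otimes\psi(x_q)),$$
and let $v$ be the tensor product of all the $v_x$.
Heights add under tensor products, so Corollary~\ref{cor:vojta} gives $h(v)\le(2r)^qCH$.

Let $\varpi$ be the exterior product of the images under $T$ of the standard basis of $W^{\otimes q}$. It is non-zero because $T$ is injective.
Fix $I\subset\{1,\dots,q\}$.
Split $R_i$ into the two halves $(y_1,y_3,w)$ and $(y_2,y_4,w)$ if $i\in I$, and into $(y_1,y_4,w)$ and $(y_2,y_3,w)$ otherwise.
This splits $R_1\times\dots\times R_q$ into $2^q$ blocks.
If a block is the product of halves with determinants $\delta_1,\dots,\delta_q$, the exterior product of the $v_x$ over the block is
$$\pm(\delta_1\cdots\delta_q)^{r^{q-1}}\varpi.$$
Each half occurs in $2^{q-1}$ blocks. So, with $e=(2r)^{q-1}$, the tensor product of these exterior products is, up to sign,
\begin{equation}
\label{eq:blocks}
\Bigl(\prod_{i\in I}p(u_i)\prod_{i\notin I}p'(u_i)\Bigr)^e\varpi^{\otimes2^q}.
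\end{equation}
Thus \eqref{eq:blocks} is the image of $v$ under a linear map with integer coefficients which does not depend on the points.
Collecting all the sets $I$, the same is true of the vector
$$\bigotimes_{i=1}^q\bigl(p(u_i)^e,p'(u_i)^e\bigr)\otimes\varpi^{\otimes2^q}.$$
Such a linear map increases heights by at most $O(1)$. Therefore
$$e\sum_{i=1}^qh(\chi(u_i))+2^qh(\varpi)\le(2r)^qCH+O(1).$$
Since $h(\varpi)\ge0$, we may take $C_1=2rC+1$.
\end{proof}

\begin{corollary}
\label{cor:adjoint}
There exist a countable field $F\supset F_0$ and a basis of $W$ in which $h(\psi(x))=o(H)$ for every small point $x$ generic over $F$.
\end{corollary}

\begin{proof}
For each $j\ge1$ there is a finitely generated extension $F_j$ of $F_0$ such that every configuration independent over $F_j$ satisfies $h(\chi)\le H/j$.
Otherwise we could choose successively configurations $u_i$, independent over $F_0(u_1,\dots,u_{i-1})$, with $h(\chi(u_i))>H/j$. This contradicts Lemma~\ref{lem:cross} for $q>jC_1$.
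Let $F'$ be the compositum of the $F_j$. Every configuration independent over $F'$ satisfies $h(\chi)=o(H)$.

By Lemma~\ref{lem:generic} there are small points $z_0,\dots,z_r$ independent over $F'$. Put $F=F'(z_0,\dots,z_r)$.
Take the basis $\psi(z_1),\dots,\psi(z_r)$ of $W$, scaled so that its sum is $\psi(z_0)$.
Let $x$ be small and generic over $F$, and let $c_1,\dots,c_r$ be the coordinates of $\psi(x)$.
For $2\le i\le r$, let $w$ consist of the points $z_j$ with $j\ne0,1,i$. Expanding the determinants gives
$$c_i/c_1=\chi(x,z_0,z_1,z_i,w).$$
This configuration is independent over $F'$, so $h(c_i/c_1)=o(H)$.
\end{proof}

\subsection{Construction of the frame}

\begin{lemma}
\label{lem:rescaling}
The system $(V,g)$ has a rescaling.
\end{lemma}

\begin{proof}
Choose $m$ so large that $\cK(m)$ is globally generated and $\dim E_m\ge2$.
Apply Corollary~\ref{cor:adjoint} to $m$ and to $m+1$.
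We obtain a countable field $F\supset F_0$ and bases $\sigma$ of $E_m\otimes\Omega$ and $\sigma'$ of $E_{m+1}\otimes\Omega$, written as column vectors, with the following property.
If $\Sigma$ is the set of small points generic over $F$, then for $x\in\Sigma$ the vectors $\sigma(x)$ and $\sigma'(x)$ are proportional to vectors over $\Omega_H^\circ$.
The set $\Sigma$ is dense by Lemma~\ref{lem:generic}. Also $g(\Sigma)\subset\Sigma$, since $g$ is dominant and defined over $F_0$.

Let $\cA$ be the space of matrices $Q$ over $\Omega$ such that $Q\sigma'=\varphi_Q\,\sigma$ for some rational section $\varphi_Q$ of $\cO_V(1)$.
The map $Q\mapsto\varphi_Q$ is injective, because the entries of $\sigma'$ are linearly independent.
Its image contains $H^0(V,\cO_V(1))$.
Conversely, $\varphi_Q$ multiplies generators of $\cK(m)$ into $\cK(m+1)$. So it is locally integral over $\cO_V$, and it is regular because $V$ is normal.
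Thus $\cA$ is identified with the space of linear forms on $\P^N$.

A matrix lies in $\cA$ if and only if $Q\sigma'(x)\wedge\sigma(x)=0$ for all $x\in\Sigma$.
These are linear equations over $\Omega_H^\circ$, so $\cA$ has a basis $Q_0,\dots,Q_N$ over this field.
The forms $\varphi_{Q_0},\dots,\varphi_{Q_N}$ are the coordinates of a moving frame $M$.
Given $x\in\Sigma$, choose $i$ with $\sigma_i(x)\ne0$. Then
$$M^{-1}x=[(Q_0\sigma'(x))_i:\dots:(Q_N\sigma'(x))_i]\in\P^N(\Omega_H^\circ).$$
In the frame $M$, the graph of $g$ therefore contains a dense set of points $(M^{-1}x,M^{-1}g(x))$ over $\Omega_H^\circ$. Hence it is defined over $\Omega_H^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:main}]
Let $H$ be the scale, and suppose first that it is bounded. By Lemmas~\ref{lem:fields} and~\ref{lem:scale}, in some frame the system is defined over $\Qb$.
In this frame the small points are represented by sequences of uniformly bounded degree and, by Lemma~\ref{lem:canonical}, of uniformly bounded height.
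By Northcott's theorem there are finitely many of them, so they are not dense.

Now suppose that $H$ is unbounded and that the small points are dense.
As $V$ is irreducible and spans $\P^N$, there are $N+2$ small points in general position.
By Lemma~\ref{lem:frame}, after a change of frame over $\K$, the system is defined over $\K\cap\Omega_H$. This changes neither the scale nor the density of the small points.
Lemma~\ref{lem:rescaling} now gives a rescaling, contrary to Lemma~\ref{lem:scale}.
\end{proof}

\section{Uniform bounds}
\label{sec:uniform}

\begin{proof}[Proof of Theorem~\ref{ithr:1}]
Suppose that for every $n$ there are an extension $K_n$ of $k$ of degree at most $D$ and a map $f_n\in\End(K_n)$ with at least $n$ preperiodic points in $\P^N(K_n)$.
They define a field $\K$ and a map $f\in\End(\K)$.
Let $\Lambda$ be the set of $x\in\P^N(\K)$ such that $x_n$ is preperiodic under $f_n$ for almost all $n$. It is infinite and $f(\Lambda)\subset\Lambda$.

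The Zariski closure of $\Lambda$ in $\P^N_\Omega$ has positive dimension.
Since $f$ is finite, it maps each component of maximal dimension onto such a component.
So one of them, say $V_0$, satisfies $f^p(V_0)=V_0$ for some $p\ge1$.
The set $\Lambda\cap V_0$ is dense in $V_0$, and therefore $V_0$ is defined over $\K$.

Let $\theta:V\to V_0$ be the normalization and $g:V\to V$ the lift of $f^p$. Both are defined over $\K$.
The line bundle $\mathcal L=\theta^*\cO(1)$ is ample and $g^*\mathcal L\simeq\mathcal L^{\otimes d^p}$.
Embed $V$ by the complete linear series of a power of $\mathcal L$, so large that the embedding is projectively normal.
Then $g$ is given by forms of degree $d^p$, and $(V,g)$ is a system defined over $\K$.

The points of $\Lambda$ in the open subset of $V_0$ over which $\theta$ is an isomorphism lift to a dense subset of $V(\K)$.
For almost all $n$, the map $\theta_n$ has finite fibers and $\theta_n\circ g_n=f_n^p\circ\theta_n$.
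So, for each such lift $x$, the point $x_n$ is preperiodic under $g_n$ for almost all $n$, and $\hh(x)=0$.
Hence the small points are dense, contrary to Theorem~\ref{thr:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithr:2}]
Suppose that (1) fails for all $\delta$ and $b$. Then for every $n$ there are $K_n$ and $f_n\in\End(K_n)$ such that the set
$$\Lambda_n=\{x\in\P^N(K_n)\mid\hh_{f_n}(x)\le H_{K_n}(f_n)/n\}$$
lies on no hypersurface of degree at most $n$.
Let $H$ be the scale of the system $(\P^N,f)$ over $\K$, and put $H^*=(H_{K_n}(f_n))_n$.
The set $\Lambda$ of sequences with $x_n\in\Lambda_n$ is Zariski dense, and its points satisfy $\hh=o(H^*)$.

Choose $N+2$ points of $\Lambda$ in general position.
By Lemmas~\ref{lem:frame} and~\ref{lem:canonical} there is $M\in\PGL_{N+1}(\K)$ such that
$$h(M^{-1}\circ f\circ M)\le O(H)+o(H^*).$$
By the definition of $H^*$, this gives $H^*\le O(H)+o(H^*)$, that is, $H^*=O(H)$.
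So the points of $\Lambda$ are small, contrary to Theorem~\ref{thr:main}. This proves (1).

For (2), let $\delta$ and $b$ be as in (1). Consider the variety of triples $(f,R,x)$, where $f\in\End$, $R$ is a hypersurface of degree $b$ and $x\in\P^N$.
The closed subsets
$$Y_j=\{(f,R,x)\mid x,f(x),\dots,f^j(x)\in R\}$$
decrease, so there is $J$ such that $Y_j=Y_J$ for all $j\ge J$.
If $x\in\P^N(K)$ has a dense orbit, the points $x,\dots,f^J(x)$ therefore lie on no hypersurface of degree at most $b$.
By (1), one of them has canonical height greater than $\delta H_K(f)$, and so $\hh_f(x)>d^{-J}\delta H_K(f)$.
Both assertions hold after replacing $\delta$ by $d^{-J}\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AVA} D.~Abramovich and A.~V\'arilly-Alvarado, \emph{Level structures on abelian varieties and Vojta's conjecture}, with an appendix by K.~Madapusi Pera, Compos. Math. 153 (2017), 373--394.

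\bibitem{Benedetto} R.~L. Benedetto, \emph{Preperiodic points of polynomials over global fields}, J. Reine Angew. Math. 608 (2007), 123--153.

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{CS} G.~S. Call and J.~H. Silverman, \emph{Canonical heights on varieties with morphisms}, Compos. Math. 89 (1993), 163--205.

\bibitem{CHM} L.~Caporaso, J.~Harris and B.~Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem{CH} Z.~Chatzidakis and E.~Hrushovski, \emph{Difference fields and descent in algebraic dynamics. I}, J. Inst. Math. Jussieu 7 (2008), 653--686.

\bibitem{Fakhruddin} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003), 109--122.

\bibitem{FG} C.~Favre and C.~Gong, \emph{Non-Archimedean techniques and dynamical degenerations}, preprint, 2024.

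\bibitem{GaoGu} Z.~Gao and K.~Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.

\bibitem{Ih} S.~Ih, \emph{Height uniformity for algebraic points on curves}, Compos. Math. 134 (2002), 35--57.

\bibitem{JiXie} Z.~Ji and J.~Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem{Kiwi} J.~Kiwi, \emph{Rescaling limits of complex rational maps}, Duke Math. J. 164 (2015), 1437--1470.

\bibitem{Kollar} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves. I}, Ann. of Math. 123 (1986), 11--42.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry. I, II}, Springer, 2004.

\bibitem{Looper1} N.~R. Looper, \emph{Dynamical uniform boundedness and the $abc$-conjecture}, Invent. Math. 225 (2021), 1--44.

\bibitem{Looper2} N.~R. Looper, \emph{The uniform boundedness and dynamical Lang conjectures for polynomials}, arXiv:2105.05240.

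\bibitem{Luo} Y.~Luo, \emph{Trees, length spectra for rational maps via barycentric extensions, and Berkovich spaces}, Duke Math. J. 171 (2022), 2943--3001.

\bibitem{Merel} L.~Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996), 437--449.

\bibitem{MS} P.~Morton and J.~H. Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994), no.~2, 97--110.

\bibitem{Silverman} J.~H. Silverman, \emph{The arithmetic of dynamical systems}, Graduate Texts in Mathematics 241, Springer, 2007.

\bibitem{Viehweg} E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983), 329--353.

\bibitem{Vojta87} P.~Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Mathematics 1239, Springer, 1987.

\bibitem{Vojta98} P.~Vojta, \emph{A more general $abc$ conjecture}, Internat. Math. Res. Notices (1998), no.~21, 1103--1116.

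\bibitem{Yap} J.~W. Yap, \emph{On the number of small points for rational maps}, preprint.

\bibitem{Zhang} R.~Zhang, \emph{Dynamical uniform boundedness for unicritical polynomials}, arXiv:2609.13431.

\end{thebibliography}

\end{document}
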